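\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\osc}{osc}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Neither shrinking nor boundedly complete]{Saturation under a ceiling, hidden attractors and a Banach space with neither shrinking nor boundedly complete sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

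\setcounter{section}{-1}
\section{Introduction}

The aim of this paper is to construct a Banach space in which no basic sequence is shrinking and no basic sequence is boundedly complete. By a theorem of R.C. James \cite{J1}, a basic sequence spans a reflexive space exactly when it has both properties. The basis of $c_0$ has the first and the basis of $\ell_1$ has the second. W.T. Gowers \cite{G} proved that a Banach space need not contain $c_0$, $\ell_1$ or an infinite dimensional reflexive subspace. His space has a boundedly complete basis and its predual has a shrinking one. Thus the following weaker form of the classical trichotomy problem was left open.

\begin{problem}
Does every infinite dimensional Banach space contain a basic sequence which is either shrinking or boundedly complete?
\end{problem}

We show that the answer is negative, even if one is allowed to pass to quotients. Spaces are real and subspaces are closed. A \emph{subquotient} is an infinite dimensional quotient of a subspace. Our results are the following.

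\begin{itemize}
\item There is a Banach space $X$ with a bimonotone basis such that every subquotient of $X$ has nonseparable dual and fails the point of continuity property (Theorems \ref{thdual} and \ref{thpcp}).
\end{itemize}
So no subquotient of $X$ is an Asplund space and none has the Radon--Nikod\'ym property. In particular none is reflexive or isomorphic to $c_0$ or $\ell_1$.
\begin{itemize}
\item Every subquotient of $X$ is hereditarily indecomposable (HI) (Theorem \ref{thhi}).
\item If $V$ is a subquotient of $X$, then neither $V$ nor $V^*$ contains a shrinking or a boundedly complete basic sequence (Corollary \ref{cormain}).
\end{itemize}
Thus $X^*$ is a nonseparable dual counterexample to the Problem. The last statement cannot be extended to second duals. Indeed, the second dual of a separable space with nonseparable dual contains an unconditional basic sequence \cite{ADK}, and hence $c_0$, $\ell_1$ or a reflexive subspace.

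The rest of the introduction has three subsections. The first relates these results to earlier examples, and the other two describe the method.

\subsection{Shrinking and boundedly complete sequences}

A space has the \emph{point of continuity property} (PCP) if every nonempty closed bounded subset has a point at which its relative weak and norm topologies agree. A space with a boundedly complete basis is isomorphic to a separable dual, so it has the Radon--Nikod\'ym property (RNP), and RNP implies PCP. Conversely, every infinite dimensional space with PCP contains a boundedly complete basic sequence \cite{GhM}. Also, every infinite dimensional space with separable dual contains a shrinking basic sequence \cite[Section 1.b]{LT}. Therefore the Problem asks whether every infinite dimensional space has an infinite dimensional subspace which is Asplund or has RNP.

Each alternative has been excluded separately. Gowers' space and its HI variant \cite{PR} contain no shrinking sequence. The spaces of Argyros and Motakis without reflexive subspaces \cite{AM1,AM2} contain no boundedly complete sequence, but they have separable duals. The work closest to ours is that of Argyros, Arvanitakis and Tolias \cite{AAT}. They distinguish a boundedly complete and a shrinking James tree property, and for each of the two they construct spaces having it hereditarily. Which one occurs is determined by the type of the basis. Their nonseparable HI space without reflexive subspaces contains a subspace with a shrinking basis. To our knowledge, no earlier example excludes both alternatives, even for subspaces alone.

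\subsection{Saturation under a ceiling}

A norming set which is closed under the operations $m_j^{-1}(f_1+\dots+f_{n_j})$, with $n_j/m_j\to\infty$, makes the basis boundedly complete. So the operations have to be restricted. The idea of restricting them in order to keep certain sums of vectors bounded is due to Argyros and Motakis \cite{AM1}.

Our restriction is given by a seminorm fixed in advance, which we call the \emph{ceiling}. We place two weighted trees $T_0$ and $T_1$ in $\N$. The segments of $T_0$ define functionals, which are put in the ground set. The segments of $T_1$ define vectors, and an operation is permitted only when its result is small on these vectors. Proposition \ref{propop} shows that enough operations survive, even inside the annihilator of an arbitrary subspace. This gives an auxiliary space $\X$.

\subsection{Hidden attractors}

The main tool is the attractors method of \cite{AAT}. An attractor is a functional
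\[
 a=\frac1{m_j}\sum_{k=1}^{n_j}(f_k+e^*_{l_k}),
\]
where the coordinate $l_k$ codes the preceding terms. If the $x_k$ are suitable vectors with $f_k(x_k)=1$, then
\[
 \Big\|\frac1{m_j^2}\sum_kf_k+\frac1{m_j^2}\sum_ke^*_{l_k}\Big\|\le\frac1{m_j},
 \qquad
 \Big\|\frac{m_j}{n_j}\sum_kx_k-\frac{m_j}{n_j}\sum_ke_{l_k}\Big\|\le\frac{2400}{m_j}.
\]
We use the first relation on $T_0$, as in \cite{AAT}, to attract bounded sums of functionals. We use the second on $T_1$ to attract bounded sums of vectors. Then we hide the two trees in opposite ways, by setting
\[
 X=\overline{\spann}\{e_n:n\notin T_1\}\big/\,\overline{\spann}\{e_n:n\in T_0\}.
\]
On $X$ the vectors $e_l$, $l\in T_0$, and the functionals $e_l^*$, $l\in T_1$, are zero. For this reason both relations remain available in every subquotient. Factoring out the coordinates of attractors in order to obtain nonseparable duals already appears in \cite[Section 4]{AAT}. Codings, rapidly increasing sequences and exact pairs go back to \cite{MR,S,GM}.

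Section 1 contains the two trees and the estimate for the ceiling. In Section 2 we define $\X$ and estimate the attracting sequences. Section 3 describes $\X^*$, and Section 4 produces exact pairs in subquotients. The results stated above are proved in Section 5. The appendix contains the proof of the basic inequality.

\section{The weighted James trees and the ceiling}

In this section we define the trees and prove the facts about them that will be needed. The norm of $\X$ plays no role here.

For a scalar sequence $z$ and an interval $E$ of $\N$, $Ez$ denotes the restriction of $z$ to $E$. We write $\ran z$ for the least interval containing $\supp z$, and $z<z'$ when $\supp z<\supp z'$. Block sequences may have zero terms.

We put $n_0=1$ and choose inductively powers of two $m_j\ge2$, so large that $m_j\ge m_{j-1}^2$ for $j>1$ and
\begin{equation}\label{par}
 n_j:=5m_j^2(4n_{j-1})^{2\log_2m_j+1}\quad\text{satisfies}\quad 7(1+\ln n_j)<m_j^{1/2}.
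\end{equation}
This is possible because, for fixed $n_{j-1}$, $\ln n_j=O(\ln m_j)$. Note that $n_j\ge m_j^6$, that $\ln m_j/\ln n_j\to0$, and that $m_{2l}\ge l^4$ for all $l$.

\begin{definition}\label{deftree}
{\bf (the trees $T_0$ and $T_1$)}
We generate a countable forest $T$. Each node has a colour in $\{0,1\}$, an odd index $j$ and a rank in $\{0,\dots,n_j\}$. Each node $l$ of positive rank also has a label $f_l\in c_{00}$.
\begin{enumerate}
\item[(i)] For every colour and every odd $j$ there are infinitely many roots with that colour, index $j$ and rank $0$.
\item[(ii)] Let $l$ have index $j$ and rank $k<n_j$. For every $f\in c_{00}$ with rational coordinates, $l$ has infinitely many children with its own colour, index $j$, rank $k+1$ and label $f$.
\item[(iii)] Let $l$ have index $j$ and rank $n_j$. For every odd $j'$, $l$ has infinitely many children with its own colour, index $j'$ and rank $0$.
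\end{enumerate}
We identify the nodes with distinct even integers, so that every node is larger than its parent and every node of index $j$ is at least $n_j$. The set of nodes of colour $\nu$ is denoted by $T_\nu$.
\end{definition}

A \emph{branch} is an infinite path starting at a root. A \emph{segment} is the intersection of a branch with an interval of $\N$, and it may be empty. Distinct branches have finite intersection. A \emph{$j$-chain} is a segment $l_0<l_1<\dots<l_{n_j}$ in which $l_k$ has index $j$ and rank $k$. If two $j$-chains have a common node, then it has the same position in both, and the chains agree up to that position.

Nodes of rank $0$ have weight $w(l)=0$. For a node of positive rank and index $j$ we put
\[
 w(l)=m_j^{-2}\quad(l\in T_0),\qquad w(l)=m_j/n_j\quad(l\in T_1).
\]
For $s\subset T$ we write $\ip zs=\sum_{l\in s}w(l)z(l)$, whenever this sum is finite.

\begin{definition}
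{\bf (thin sequences)}
A block sequence $(z_i)$ is \emph{thin on $T_\nu$} if the numbers $\ip{z_i}s$, for $s$ a segment of $T_\nu$, are uniformly bounded, and the following holds. For every $\delta>0$ there is $M(\delta)$ such that, for all but finitely many $i$, every family of pairwise disjoint segments $s$ of $T_\nu$ with $|\ip{z_i}s|\ge\delta$ has at most $M(\delta)$ members.
\end{definition}

The next lemma belongs to the theory of the James tree space \cite{J2}. Its proof follows \cite[Section 3]{AAT}.

\begin{lemma}\label{lemjt}
Let $(z_i)$ be thin on $T_\nu$.
\begin{enumerate}
\item[(a)] There is a subsequence along which $\ip{z_i}b$ converges for every branch $b$ of $T_\nu$.
\item[(b)] Suppose that $\ip{z_i}b\to0$ for every branch $b$ of $T_\nu$, and let $\e>0$. Then there is an infinite $L\subset\N$ such that every segment $s$ of $T_\nu$ satisfies $\#\{i\in L:|\ip{z_i}s|\ge\e\}\le3$.
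\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
(a) Fix $\delta>0$. Suppose that $b_1,\dots,b_p$ are distinct branches and that $|\ip{z_i}{b_r}|\ge\delta$ for all $r\le p$ and all $i$ in an infinite set $L$. For large $i$ the segments $b_r\cap\ran z_i$ are disjoint, so $p\le M(\delta)$. Choose such a system with $p\ge0$ maximal. Every other branch $b$ then satisfies $\limsup_{i\in L}|\ip{z_i}b|\le\delta$. Repeating this inside $L$ with $\delta\to0$ and diagonalizing, we get a subsequence along which $\ip{z_i}b\to0$ for all but countably many $b$. A second diagonalization deals with the remaining branches.

(b) Call a pair $i<k$ linked if some branch $b$ satisfies $|\ip{z_i}b|\ge\e$ and $|\ip{z_k}b|\ge\e$. Suppose that all pairs from an infinite set $L$ are linked.

Two branches with different traces on $[1,\min\supp z_k)$ are disjoint on $\ran z_k$. Hence, for large $k\in L$, the branches $b$ with $|\ip{z_k}b|\ge\e$ have at most $M=M(\e)$ such traces. Let $b_{k,1},\dots,b_{k,M}$ represent them, with repetitions if necessary. Along a subsequence of $k\in L$, each $b_{k,r}$ converges pointwise to a set $c_r$, which is finite or a branch. For $i\in L$ and large $k\in L$, some $r$ satisfies $|\ip{z_i}{b_{k,r}}|\ge\e$. Therefore some $r$ satisfies $|\ip{z_i}{c_r}|\ge\e$. One $r$ works for infinitely many $i$. Then $c_r$ is a branch, contrary to the hypothesis.

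By Ramsey's theorem there is an infinite $L$ containing no linked pair. If $s=b\cap E$, then $\ip{z_i}s$ equals $0$ or $\ip{z_i}b$, except for the at most two $z_i$ that are cut by the interval $E$. This proves (b).
\end{proof}

\begin{definition}
{\bf (the ceiling)}
Let $\gamma(N)=N/(1+\ln N)$ for $N\ge1$, and $\gamma(0)=0$. For a scalar sequence $f$ we put
\[
 \|f\|_S=\sup\frac1{\gamma(N)}\sum_{r=1}^N|\ip f{s_r}|,
\]
where the supremum is over all $N\ge1$ and all pairwise disjoint finite segments $s_1,\dots,s_N$ of $T_1$.
\end{definition}

Clearly $\|Ef\|_S\le\|f\|_S$ for every interval $E$. Since $\gamma(N)\ge1$ for $N\ge1$, we have $\|f\|_S\le\sum_{l\in T_1}w(l)|f(l)|$. Since $\gamma(N)/N\to0$, every $\|\cdot\|_S$-bounded block sequence is thin on $T_1$.

\begin{proposition}\label{propceil}
Let $(z_i)$ be a block sequence such that $\|z_i\|_S\le A$ for all $i$ and $\ip{z_i}b\to0$ for every branch $b$ of $T_1$. Then for every $n$ there is $F\subset\N$ with $\#F=n$ and
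\[
 \Big\|\sum_{i\in F}z_i\Big\|_S\le5A(1+\ln n).
\]
\end{proposition}

\begin{proof}[\bf Proof]
We choose $F=\{i_1<\dots<i_n\}$ inductively. Suppose that $i_p$ has been chosen. As $s$ ranges over the segments of $T_1$, $|\ip{z_{i_p}}s|$ takes finitely many values. Let $\e_p>0$ be such that $n\e_p$ is smaller than each nonzero one. We apply Lemma \ref{lemjt}(b) with $\e_p$ to the indices still available, and take all later indices from the resulting set.

Let $s$ be a segment of $T_1$, and let $p$ be least with $\ip{z_{i_p}}s\ne0$, if there is such a $p$. At most three later terms have modulus at least $\e_p$, and the moduli of the other later terms add up to at most $|\ip{z_{i_p}}s|$. So in all cases
\[
 \sum_{i\in F}|\ip{z_i}s|\le5\max_{i\in F}|\ip{z_i}s|.
\]
Given $N$ disjoint segments $s_r$, assign each to an index at which this maximum is attained. If $N_i$ segments are assigned to $i$, then
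\[
 \sum_{r=1}^N\Big|\Big\langle\sum_{i\in F}z_i,s_r\Big\rangle\Big|\le5A\sum_{i\in F}\gamma(N_i).
\]
For $N_i\ge1$ we have $(1+\ln N)/(1+\ln N_i)\le1+\ln(N/N_i)$. Hence, by the concavity of the logarithm,
\[
 \sum_{i\in F}\frac{\gamma(N_i)}{\gamma(N)}\le1+\sum_{N_i\ge1}\frac{N_i}N\ln\frac N{N_i}\le1+\ln n.\qedhere
\]
\end{proof}

\section{The extension $\X$ with attractors}

In this section we define the auxiliary space and prove the upper estimate on which both uses of the attractors depend. For a segment $s$ of $T_0$ we put $s^*=\sum_{l\in s}w(l)e_l^*$. For a finite segment $s$ of $T_1$ we put $\hat s=\sum_{l\in s}w(l)e_l$.

\begin{definition}
{\bf (the ground set)}
The set $G$ consists of the functionals $\pm e_n^*$ and of all sums $\sum_{r=1}^N\pm s_r^*$, where $s_1,\dots,s_N$ are pairwise disjoint finite segments of $T_0$ contained in $[N,\infty)$.
\end{definition}

This way of connecting segments is taken from \cite{AT} and \cite[Section 6]{AAT}.

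\begin{definition}\label{defD}
{\bf (the norming set)}
Let $D$ and $D_j$, $j\in\N$, be the smallest subsets of $c_{00}$ with the following properties.
\begin{enumerate}
\item[(i)] $D$ is the rational convex hull of $K=G\cup\bigcup_jD_j$.
\item[(ii)] Let $j$ be even, let $f_1<\dots<f_d$ belong to $D$ with $d\le2n_j$, and let $f=m_j^{-1}(f_1+\dots+f_d)$. If $\|f\|_S\le m_j^{-1/2}$, then $f\in D_j$.
\item[(iii)] Let $j$ be odd and let $(l_k)_{k=0}^{n_j}$ be a $j$-chain such that $l_{k-1}<\supp f_{l_k}<l_k$ and $f_{l_k}\in D_{2l_{k-1}}$ for $1\le k\le n_j$. We call
\[
 a=\frac1{m_j}\sum_{k=1}^{n_j}(f_{l_k}+e^*_{l_k})
\]
an {\bf attractor}. Then $\pm Ea\in D_j$ for every interval $E$.
\end{enumerate}
The space $\X$ is the completion of $c_{00}$ under the norm $\|x\|=\sup_{f\in D}f(x)=\sup_{f\in K}f(x)$.
\end{definition}

These sets are increasing unions, obtained from $G$ by applying the rules repeatedly. By induction they are symmetric and closed under restriction to intervals, and their members have rational coordinates of modulus at most $1$. Each $f\in D_j$ is $m_j^{-1}$ times a sum of at most $2n_j$ successive members of $D$, so $\|f\|_\infty\le1/m_j$. Thus $(e_n)$ is a normalized bimonotone basis of $\X$. By the bipolar theorem, $B_{\X^*}$ is the pointwise closure of $D$.

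\begin{lemma}\label{lemS}
We have $\|\phi\|_S\le2\|\phi\|$ for every $\phi\in\X^*$. In particular $\|\hat s\|\le2$ for every finite segment $s$ of $T_1$.
\end{lemma}

\begin{proof}[\bf Proof]
By convexity and pointwise lower semicontinuity, it suffices to show that $\|f\|_S\le2$ for $f\in K$. This is clear on $G$ and on $D_j$ for even $j$. Every node $l$ of index $j$ satisfies
\begin{equation}\label{big}
 m_{2l}\ge l^4\ge n_j^4.
\end{equation}
So, for an attractor $a$ of index $j$, each $\|f_{l_k}\|_S\le n_j^{-2}$, and $\|a\|_S\le m_j^{-1}(n_j^{-1}+m_j)\le2$.
\end{proof}

For a finite block sequence $(y_k)$ and an interval $I$ of indices we write $y_I=\sum_{k\in I}y_k$. The next proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{propbasic}
{\bf (the basic inequality)}
Let $(y_k)_{k=1}^{n_j}$ be a block sequence with $\|y_k\|\le C$, and let $m_j^{-2}\le\theta\le1$. Suppose that
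\[
 |g(y_I)|\le C(5+\theta\,\#I)
\]
for every interval $I$ and every $g\in G\cup\bigcup_{i\ge j}D_i$. Then $y=\sum_{k=1}^{n_j}y_k$ satisfies $\|y\|\le2C\theta n_j$. Moreover $|g(y)|\le2C\theta n_j/m_i$ whenever $g\in D_i$ and $i<j$.
\end{proposition}

\begin{definition}
{\bf (rapidly increasing sequences)}
A block sequence $(y_k)_{k=1}^n$ is a $C$-R.I.S. if $\|y_k\|\le C$ for all $k$ and there are integers $i_1<\dots<i_n$ such that
\begin{enumerate}
\item[(a)] $|g(y_k)|\le C/m_i$ whenever $g\in D_i$ and $i<i_k$;
\item[(b)] $n\max\supp y_k\le m_{i_{k+1}}$ for $k<n$.
\end{enumerate}
\end{definition}

For such a sequence, for all $i$, all $g\in D_i$ and all intervals $I$,
\begin{equation}\label{ris}
 |g(y_I)|\le C(2+\#I/m_i).
\end{equation}
Indeed, the terms with $i<i_k$ are bounded by (a). A term with $i_{k+1}\le i$ is at most $\|g\|_\infty\|y_k\|_{\ell_1}\le C/n$. At most one term remains, and it is bounded by $C$.

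\begin{definition}
{\bf (exact pairs)}
Let $j$ be even, $x\in c_{00}$ and $f\in D_j$. The pair $(x,f)$ is \emph{$(C,j)$-exact} if $f(x)=1$, $\|x\|\le C$, and
\[
 |g(x)|\le\frac C{m_j}\quad(g\in G),\qquad
 |g(x)|\le\frac C{\min\{m_i,m_j\}}\quad(g\in D_i,\ i\ne j).
\]
\end{definition}

\begin{definition}
{\bf (attracting sequences)}
An \emph{attracting sequence} $\chi$ of odd index $j$ consists of a $j$-chain $(l_k)_{k=0}^{n_j}$ and of vectors $(x_k)_{k=1}^{n_j}$ such that, for each $k\ge1$, $(x_k,f_{l_k})$ is a $(600,2l_{k-1})$-exact pair whose two members are supported in $(l_{k-1},l_k)$. The colour of $\chi$ is that of its chain, and its range is $[l_0,l_{n_j}]$. We denote by $a_\chi$ the attractor of the chain and put
\[
 g_\chi=\frac1{m_j^2}\sum_{k=1}^{n_j}e^*_{l_k},\quad
 y_\chi=\frac{m_j}{n_j}\sum_{k=1}^{n_j}x_k,\quad
 h_\chi=\frac{m_j}{n_j}\sum_{k=1}^{n_j}e_{l_k},\quad
 d_\chi=m_j(y_\chi-h_\chi).
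\]
\end{definition}

\begin{proposition}\label{propatt}
Every attracting sequence $\chi$ satisfies
\[
 a_\chi(y_\chi)=1,\qquad g_\chi(d_\chi)=-1,\qquad\|d_\chi\|\le2400.
\]
\end{proposition}

\begin{proof}[\bf Proof]
The two equalities follow from the position of the supports. Put $C=600$, $n=n_j$ and $y_k=x_k-e_{l_k}$. Since $nl_k\le l_k^2\le m_{2l_k}$, the sequence $(y_k)$ is a $2C$-R.I.S. with $i_k=2l_{k-1}$. We check the hypothesis of Proposition \ref{propbasic}, with constant $2C$ and $\theta=m_j^{-2}$.

For $g\in D_i$ with $i>j$ it follows from \eqref{ris}, because $m_i\ge m_j^2$. For $g\in G$, exactness and \eqref{big} give $\sum_k|g(x_k)|\le C/n^3$, while $\sum_{k\in I}|g(e_{l_k})|\le1+\#I/m_j^2$.

It remains to consider $g=\pm Ea'$, where $a'$ is the attractor of a $j$-chain $(l'_k)$. Let $r$ be the largest $k$ with $l_k=l'_k$, and let $r=-1$ if the chains are disjoint. For $1\le k\le r$,
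\[
 a'(y_k)=m_j^{-1}\big(f_{l_k}(x_k)-1\big)=0.
\]
So $g(y_k)=0$ for all these $k$, except for at most two for which $E$ cuts $y_k$. Together with $k=r+1$, the exceptions contribute at most $6C$.

Now let $k\ge r+2$. Neither $l_{k-1}$ nor $l_k$ belongs to the second chain. In particular $2l_{k-1}\ne2l'_{p-1}$ for every $p$. Exactness and \eqref{big} give
\[
 |(Ef_{l'_p})(x_k)|\le C/n^4,\qquad|e^*_{l'_p}(x_k)|\le C/n^4,\qquad|a'(e_{l_k})|\le1/n^4.
\]
Hence these $k$ contribute at most $n(2nC+1)/n^4\le2C$ in total. So $|g(y_I)|\le8C$.

Proposition \ref{propbasic} now yields $\|\sum_ky_k\|\le4Cn/m_j^2$, that is, $\|d_\chi\|\le4C$.
\end{proof}

\section{The structure of $\X^*$}

To work in arbitrary quotients, we must apply the even operations to functionals which are not close to finitely supported ones. In this section we show that their tails add up as in $c_0$, and that this suffices. Quotients of the form $c_0(\Gamma)$ are used for a related purpose in \cite{AT} and \cite[Section 6]{AAT}.

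Let $\Gamma$ be the set of branches of $T_0$. For $b\in\Gamma$ we have $b^*\in B_{\X^*}$. For $c\in c_{00}(\Gamma)$ and $\phi\in\X^*$ put
\[
 c^*=\sum_{b\in\Gamma}c(b)b^*,\qquad\rho(\phi)=\lim_N\|[N,\infty)\phi\|.
\]
The seminorm $\rho$ vanishes on $c_{00}$. Far enough tails of finitely many distinct branches are disjoint, and their signed sums are pointwise limits of members of $G$. By convexity,
\begin{equation}\label{c0}
 \rho(c^*)\le\|c\|_\infty.
\end{equation}

\begin{proposition}\label{propdual}
\begin{enumerate}
\item[(a)] The space $\X$ does not contain $\ell_1$.
\item[(b)] For every $\phi\in B_{\X^*}$ and $\e>0$ there is $c\in c_{00}(\Gamma)$ with $\|c\|_\infty\le1$ and $\rho(\phi-c^*)<\e$.
\end{enumerate}
\end{proposition}

\begin{proof}[\bf Proof]
Let $\overline K$ be the $w^*$ closure of $K$. We first show that every $\phi\in\overline K$ is, up to a finitely supported functional, of one of the forms
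\begin{equation}\label{forms}
 c^*\ \text{ with }\|c\|_\infty\le1,\qquad\text{or}\qquad\psi/2\ \text{ with }\|\psi\|\le1.
\end{equation}
We may suppose that $\phi$ has infinite support. As $\|f\|_\infty\le1/m_j$ on $D_j$, $\phi$ is the limit of a sequence from $G$ or from a single $D_j$. In the first case the number of segments stays bounded, since $\phi\ne0$. So $\phi$ is a finite signed sum of disjoint segments, and the infinite ones are tails of distinct branches. In the second case $\phi$ is $m_j^{-1}$ times a finite sum of successive members of $B_{\X^*}$, of which only the last is infinitely supported. This proves \eqref{forms}.

(a) It suffices to find a weakly Cauchy subsequence of a given block sequence $(x_i)$ in $B_\X$. If $N\le\min\supp x_i$ and $N$ disjoint segments $s$ of $T_0$ satisfy $|\ip{x_i}s|\ge\delta$, then $N\delta\le1$ by the definition of $G$. Therefore
\begin{equation}\label{thin}
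 \text{every bounded block sequence of $\X$ is thin on $T_0$.}
\end{equation}
By Lemma \ref{lemjt}(a) we may assume that $b^*(x_i)$ converges for all $b\in\Gamma$. Put
\[
 \osc\phi=\limsup_i\phi(x_i)-\liminf_i\phi(x_i),\qquad\Omega=\sup_{\|\phi\|\le1}\osc\phi.
\]
By \eqref{forms}, $\osc\le\Omega/2$ on $\overline K$. Every $\phi\in B_{\X^*}$ is the barycentre of a probability measure on $\overline K$, so Fatou's lemma gives $\osc\phi\le\Omega/2$. Hence $\Omega=0$.

(b) Haydon's theorem \cite{H} states that, in the dual of a space not containing $\ell_1$, every $w^*$ compact convex set is the norm closed convex hull of its extreme points. The extreme points of $B_{\X^*}$ lie in $\overline K$ by Milman's theorem. The function
\[
 \Delta(\phi)=\inf\{\rho(\phi-c^*):c\in c_{00}(\Gamma),\ \|c\|_\infty\le1\}
\]
is convex and norm continuous, and $\Delta(0)=0$. By \eqref{forms},
\[
 \sup_{B_{\X^*}}\Delta=\sup_{\overline K}\Delta\le\tfrac12\sup_{B_{\X^*}}\Delta.
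\]
So $\Delta$ vanishes on $B_{\X^*}$.
\end{proof}

\begin{corollary}\label{cordual}
\begin{enumerate}
\item[(a)] Let $(x_i)$ be bounded in $\X$, with $\min\supp x_i\to\infty$ and $b^*(x_i)\to0$ for all $b\in\Gamma$. Then $(x_i)$ is weakly null.
\item[(b)] $\lim_N\|[N,\infty)\phi\|_S=0$ for every $\phi\in\X^*$.
\end{enumerate}
\end{corollary}

\begin{proof}[\bf Proof]
Both follow from Proposition \ref{propdual}(b). For (b) we also use Lemma \ref{lemS} and the fact that each $c^*$ is supported in $T_0$.
\end{proof}

The next proposition replaces the closure of the norming set under the even operations.

\begin{proposition}\label{propop}
Let $Z$ be a subspace of $\X$ and let $(y_i)$ be a weakly null block sequence with $\dist(y_i,Z)\ge\eta>0$. Let $j$ be even and $N\in\N$. Then there are $F\subset(N,\infty)$ with $\#F=n_j$, a functional $f\in D_j$ with $\supp f>N$, and $\psi\in Z^\perp$, such that
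\[
 \|f-\psi\|<\frac1{m_j},\qquad\min\{f(y_i),\psi(y_i)\}>\frac\eta{12m_j}\quad(i\in F).
\]
Moreover $m_jf$ is a sum of at most $n_j$ successive members of $D$.
\end{proposition}

\begin{proof}[\bf Proof]
Discard the first $N$ terms. Choose $\phi_i\in Z^\perp$ with $\|\phi_i\|\le1$ and $\phi_i(y_i)\ge\eta$. Choose $c_i\in c_{00}(\Gamma)$ with $\|c_i\|_\infty\le1$ and $\rho(\phi_i-c_i^*)\to0$. Passing to a subsequence, we may assume that $(\phi_i)$ has a $w^*$ limit $\phi$, that $(c_i)$ converges pointwise, and that $|\phi_k(y_i)|<\eta/4$ for $k<i$.

By Corollary \ref{cordual}(b) and a sliding hump argument, we may also assume that there are successive finite intervals $J_i$ such that $v_i=J_i(\phi_i-\phi)$ satisfies $\|\phi_i-\phi-v_i\|_S\to0$. As $\|v_i\|_S\le4$, Lemma \ref{lemjt}(a) allows us to assume that $\ip{v_i}b$ converges for every branch $b$ of $T_1$.

Put $\xi_i=\phi_{2i}-\phi_{2i-1}$, $z_i=v_{2i}-v_{2i-1}$ and $c'_i=c_{2i}-c_{2i-1}$, and rename $y_{2i}$ as $y_i$. Then $(\xi_i)$ is $w^*$ null in $Z^\perp$, with $\|\xi_i\|\le2$ and $\xi_i(y_i)>3\eta/4$. The sequence $(z_i)$ satisfies the hypotheses of Proposition \ref{propceil} with $A=8$. The $c'_i$ are finitely supported, bounded by $2$ and pointwise null. So, after passing to a further subsequence,
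\[
 \sup_{b\in\Gamma}\sum_i|c'_i(b)|\le\tfrac52,\qquad
 \sum_i\rho\big(\xi_i-(c'_i)^*\big)<\tfrac12,\qquad
 \sum_i\|\xi_i-z_i\|_S\le1,
\]
and $\sum_{k\ne i}|\xi_k(y_i)|<\eta/4$ for every $i$. By \eqref{c0}, $\rho(\sum_{i\in H}\xi_i)<3$ for every finite set $H$. A last inductive extraction therefore gives integers $N<N_1<N_2<\cdots$ such that
\begin{enumerate}
\item[(i)] $\supp y_i\subset[N_i,N_{i+1})$ and $\|[1,N_i)\xi_i\|<2^{-i-1}$;
\item[(ii)] $\|[N_{i+1},\infty)\sum_{k\in H}\xi_k\|<3$ for every $H\subset\{1,\dots,i\}$.
\end{enumerate}

Let $n=n_j$, let $F=\{i_1<\dots<i_n\}$ be given by Proposition \ref{propceil}, and put $\xi=\sum_{i\in F}\xi_i$. Then
\[
 \xi(y_i)>\eta/2\quad(i\in F),\qquad\|\xi\|_S\le1+40(1+\ln n)\le42(1+\ln n).
\]
Set $i_{n+1}=i_n+1$, $E_p=[N_{i_p},N_{i_{p+1}})$ and $E=E_1\cup\dots\cup E_n$. On $E_p$, the terms of $\xi$ before $\xi_{i_p}$ have a sum of norm less than $3$ by (ii). Those after it have a sum of norm less than $1/2$ by (i). Hence $\|E_p\xi\|<6$. In the same way $\|\xi-E\xi\|<4$.

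Put $\psi=\xi/(6m_j)\in Z^\perp$. Then $E\psi=m_j^{-1}\sum_{p=1}^nE_p\xi/6$, and by \eqref{par}
\[
 \|E\psi\|_S<m_j^{-1/2},\qquad\|E\psi-\psi\|<\frac1{m_j},\qquad
 (E\psi)(y_i)=\psi(y_i)>\frac\eta{12m_j}\quad(i\in F).
\]
Each $E_p\xi/6$ is a limit of members $f_p$ of $D$ supported in the finite interval $E_p$. For close enough approximations, $f=m_j^{-1}\sum_pf_p$ satisfies the same strict inequalities as $E\psi$. In particular $f\in D_j$. Returning to the original numbering of $(y_i)$ completes the proof.
\end{proof}

\section{Exact pairs in subquotients}

In this section $Z\subset Y$ are subspaces of $\X$ with $\dim Y/Z=\infty$, and $Q:\X\to\X/Z$ is the quotient map. We find exact pairs whose vector is close to $Y$ and whose functional is close to $Z^\perp$. The plan of lifting $\ell_1$ averages from the quotient follows Ferenczi \cite{F} and \cite[Section 2]{AAT}. By Proposition \ref{propdual}(a) and Rosenthal's theorem \cite{R}, every bounded sequence in $\X$ has a weakly Cauchy subsequence.

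\begin{lemma}\label{lemlift}
Let $(u_i)$ be a normalized weakly null sequence in $Y/Z$. After passing to a subsequence, there is a weakly null block sequence $(v_i)$ in $\X$ with $\|v_i\|\le3$, $\dist(v_i,Y)\to0$ and $\|Qv_i-u_i\|\to0$.
\end{lemma}

\begin{proof}[\bf Proof]
Choose $p_i\in Y$ with $Qp_i=u_i$ and $\|p_i\|<5/4$. We may assume that $(p_i)$ is weakly Cauchy. By Mazur's theorem there are convex combinations $p'_i$ of $\{p_k:k>i\}$ with $\|Qp'_i\|\to0$. The sequence $(p_i-p'_i)$ is weakly null and bounded by $5/2$. A subsequence of it differs from a block sequence by a norm null sequence.
\end{proof}

\begin{lemma}\label{lemavg}
Let $L\ge3$ and $N$ be integers and let $\e>0$. There is $y\in c_{00}$ with $\supp y>N$ such that
\begin{enumerate}
\item[(a)] $\|y\|\le1$, $\dist(y,Y)<\e$ and $\|Qy\|>1/6$;
\item[(b)] $|g(y)|\le2/m_i$ whenever $g\in D_i$ and $4n_i\le L$;
\item[(c)] $|s^*(y)|\le4/L$ for every segment $s$ of $T_0$.
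\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
Lift a bounded separated sequence of $Y/Z$ to a bounded sequence of $Y$, and take differences of a weakly Cauchy subsequence. This gives a normalized weakly null sequence $(u_i)$ in $Y/Z$. By Ramsey's theorem we may assume that, for each $n$, the norms $\|\sum_{i\in F}u_i\|$ with $\#F=n$ have a limit $\lambda(n)$ as $\min F\to\infty$. The function $\lambda$ is subadditive and $\lambda(1)=1$.

Lift $(u_i)$ by Lemma \ref{lemlift} and apply Proposition \ref{propop} with $\eta=1/2$. The functional $\psi\in Z^\perp$ obtained there has norm at most $2$, and $\min F$ can be arbitrarily large. Hence
\begin{equation}\label{low}
 \lambda(n_j)\ge\frac{n_j}{48m_j}\qquad\text{for every even }j.
\end{equation}
Suppose that $\lambda(L^{k+1})\le(L/2)\lambda(L^k)$ for all $k\ge0$. Expanding $n$ in base $L$, we get $\lambda(n)=O(n^\alpha)$ with $\alpha=\log_L(L/2)<1$. This contradicts \eqref{low}, since $\ln m_j/\ln n_j\to0$. So $\lambda(L^{k+1})>(L/2)\lambda(L^k)$ for some $k$, and then $\lambda(L^k)>0$ by subadditivity.

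The normalized sums of consecutive groups of $L^k$ far enough vectors $u_i$ form a weakly null sequence in $Y/Z$. The norms of its averages of $L$ terms tend to a number greater than $1/2$ as the first index tends to infinity. Lift this sequence by Lemma \ref{lemlift} and divide by $3$. We obtain a weakly null block sequence $(v_i)$ in $B_\X$ such that every average $y$ of $L$ far enough terms satisfies (a) and $\supp y>N$.

By \eqref{thin} and Lemma \ref{lemjt}(b), we may assume that each segment $s$ of $T_0$ has $|s^*(v_i)|\ge1/L$ for at most three $i$. This gives (c). Finally, let $g=m_i^{-1}\sum_rg_r\in D_i$, with at most $2n_i$ successive $g_r\in D$. The range of each $g_r$ cuts at most two terms of the average. So $|g(y)|\le(L+4n_i)/(m_iL)$, which gives (b).
\end{proof}

\begin{proposition}\label{propexact}
Let $j$ be even, $N\in\N$ and $\e>0$. There is a $(300,j)$-exact pair $(x,f)$, supported in $(N,\infty)$, with
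\[
 \dist(x,Y)<\e,\qquad\dist(f,Z^\perp)<1/m_j,
\]
and such that $m_jf$ is a sum of at most $n_j$ successive members of $D$.
\end{proposition}

\begin{proof}[\bf Proof]
We choose inductively integers $i_1<i_2<\cdots$ and a block sequence $(y_k)$ supported beyond $N$. The vector $y_k$ is given by Lemma \ref{lemavg} with $L=4n_{i_k}$ and $\dist(y_k,Y)<\e/(72m_j)$. The integer $i_{k+1}$ is chosen so that $m_{i_{k+1}}\ge n_j\max\supp y_k$. By Corollary \ref{cordual}(a), $(y_k)$ is weakly null. Let $F$ and $f$ be given by Proposition \ref{propop} with $\eta=1/6$. Then $(y_k)_{k\in F}$ is a $2$-R.I.S.

We claim that $\sum_{k\in F}|g(y_k)|\le2$ for all $g\in G$. This is clear for $g=\pm e_n^*$. Let $g$ be a signed sum of $M$ segments contained in $[M,\infty)$, and let $p\in F$ be least with $g(y_p)\ne0$. Then $M\le\max\supp y_p$. For $k>p$, Lemma \ref{lemavg}(c) gives $|g(y_k)|\le M/n_{i_k}\le1/n_j$. The claim follows.

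By the claim and \eqref{ris}, Proposition \ref{propbasic} applies with $C=2$ and $\theta=1/m_j$. So the vector $x_0=\frac{m_j}{n_j}\sum_{k\in F}y_k$ satisfies $\|x_0\|\le4$, and $|g(x_0)|\le4/m_i$ for $g\in D_i$ with $i<j$. For $g\in D_i$ with $i>j$, \eqref{ris} gives
\[
 |g(x_0)|\le\frac{4m_j}{n_j}+\frac{2m_j}{m_i}\le\frac4{m_j}.
\]
For $g\in G$ the claim gives $|g(x_0)|\le2m_j/n_j\le4/m_j$. Finally $f(x_0)>1/72$. Hence $x=x_0/f(x_0)$ has the required properties.
\end{proof}

\section{The space $X$ and its subquotients}

In this section we prove the results stated in the introduction.

\begin{definition}
{\bf (the space $X$)}
Let $Z_0=\overline{\spann}\{e_n:n\in T_0\}$ and $Y_0=\overline{\spann}\{e_n:n\notin T_1\}$, as subspaces of $\X$. We define $X=Y_0/Z_0$.
\end{definition}

The interval projections preserve $Y_0$ and $Z_0$, and $\N\setminus T$ is infinite. So the classes of the $e_n$, $n\notin T$, form a normalized bimonotone basis of $X$. The subquotients of $X$ are the spaces $Y/Z$ with
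\[
 Z_0\subset Z\subset Y\subset Y_0,\qquad\dim Y/Z=\infty.
\]
We fix such a pair, and again denote by $Q$ the quotient map modulo $Z$. The definition of $X$ is used only through the two facts
\begin{equation}\label{hidden}
 e_l\in Y\quad(l\in T_0),\qquad e_l^*\in Z^\perp\quad(l\in T_1).
\end{equation}

We call an attracting sequence of index $j$ \emph{adapted} to $(Y,Z)$ if $m_j>10^6$ and
\[
 \sum_k\dist(x_k,Y)<1,\qquad\sum_k\dist(f_{l_k},Z^\perp)<1.
\]

\begin{lemma}\label{lemexist}
Every node $l_0$ of rank $0$ and index $j$, with $m_j>10^6$, is the first node of an adapted attracting sequence.
\end{lemma}

\begin{proof}[\bf Proof]
Suppose that $l_{k-1}$ has been chosen. Proposition \ref{propexact} gives a $(300,2l_{k-1})$-exact pair $(x_k,f)$, supported beyond $l_{k-1}$, with $\dist(x_k,Y)<1/n_j$. By \eqref{big}, $\dist(f,Z^\perp)<n_j^{-4}$. Let $l_k$ be a child of $l_{k-1}$ with label $f$ which lies beyond the supports of $x_k$ and $f$.
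\end{proof}

\begin{lemma}\label{lemclose}
Let $\chi$ be an adapted attracting sequence of index $j$.
\begin{enumerate}
\item[(a)] If $\chi$ has colour $0$, there are $d\in Y$ and $g\in Z^\perp$ with $\|d-d_\chi\|<1/m_j$ and $\|g-g_\chi\|<2/m_j$.
\item[(b)] If $\chi$ has colour $1$, there is $y\in Y$ with $\|y-h_\chi\|<2401/m_j$ and $\|Qy\|>1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
(a) By \eqref{hidden}, $\dist(d_\chi,Y)<m_j^2/n_j<1/m_j$. Also
\[
 g_\chi=\frac1{m_j}a_\chi-\frac1{m_j^2}\sum_kf_{l_k}
\]
and $\|a_\chi\|\le1$. So $\dist(g_\chi,Z^\perp)<2/m_j$.

(b) Choose $y\in Y$ with $\|y-y_\chi\|<1/m_j$. Proposition \ref{propatt} gives $\|y-h_\chi\|<2401/m_j$, and so $\|y\|\le3$ by Lemma \ref{lemS}. By \eqref{hidden} there is $a\in Z^\perp$ with $\|a-a_\chi\|<1/m_j$. Since $a_\chi(y_\chi)=1$, we get $a(y)\ge1-4/m_j$. As $\|a\|\le1+1/m_j$, it follows that $\|Qy\|>1/2$.
\end{proof}

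{\bf Trees of attracting sequences.} Let $\mathcal N$ be the set of nonempty finite sequences of positive integers, ordered by extension $\preceq$, and put $\delta=10^{-6}$. For each colour $\nu$ there is a family $(\chi_t)_{t\in\mathcal N}$ of adapted attracting sequences of colour $\nu$, with indices $j_t$, such that
\begin{enumerate}
\item[(T1)] the ranges of the $\chi_t$ are pairwise disjoint and $\sum_t1/m_{j_t}<\delta$;
\item[(T2)] $\chi_t$ starts at a root if $t$ has length one, and $\chi_{t^\frown p}$ starts at a child of the last node of $\chi_t$.
\end{enumerate}
To construct it, enumerate $\mathcal N$ so that each sequence comes after its initial parts. At each step Definition \ref{deftree} provides a suitable node of rank $0$, with index as large as we wish, beyond all earlier ranges. Lemma \ref{lemexist} then applies.

\begin{theorem}\label{thdual}
Every subquotient of $X$ has nonseparable dual.
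\end{theorem}

\begin{proof}[\bf Proof]
Take the family $(\chi_t)$ of colour $0$, and let $d_t\in Y$ and $g_t\in Z^\perp$ be given by Lemma \ref{lemclose}(a). For $\alpha\in\N^\N$, the chains of the $\chi_t$ with $t\prec\alpha$ form a branch $b_\alpha$ of $T_0$. Moreover $b_\alpha^*=\sum_{t\prec\alpha}g_{\chi_t}$ in the $w^*$ topology. By (T1), the series $\sum_{t\prec\alpha}g_t$ has a $w^*$ sum $\phi_\alpha\in Z^\perp$, and $\|\phi_\alpha-b_\alpha^*\|<2\delta$.

Let $\alpha\ne\beta$, and choose $t$ which is an initial part of $\alpha$ but not of $\beta$. Since the ranges are disjoint, $(b_\alpha^*-b_\beta^*)(d_{\chi_t})=-1$. As $\|d_t-d_{\chi_t}\|<\delta$ and $\|d_t\|\le2401$,
\[
 |(\phi_\alpha-\phi_\beta)(d_t)|\ge1-2\delta-4\cdot2401\,\delta>\tfrac12.
\]
So the $\phi_\alpha$ induce continuum many functionals on $Y/Z$, at mutual distance at least $1/4802$.
\end{proof}

\begin{theorem}\label{thpcp}
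Every subquotient of $X$ fails the point of continuity property.
\end{theorem}

\begin{proof}[\bf Proof]
Take the family $(\chi_t)$ of colour $1$, and let $y_t\in Y$ be given by Lemma \ref{lemclose}(b). By (T2), each sum $\sum_{u\preceq t}h_{\chi_u}$ equals $\hat s$ for a finite segment $s$ of $T_1$. By Lemma \ref{lemS} and (T1), the vectors
\[
 \sigma_t=\sum_{u\preceq t}Qy_u\in Y/Z
\]
have norm at most $3$.

Fix $t$. The vectors $h_{\chi_{t^\frown p}}$, $p\in\N$, are bounded, have disjoint ranges and are supported in $T_1$. They form a weakly null sequence by Corollary \ref{cordual}(a). By (T1), $\|y_{t^\frown p}-h_{\chi_{t^\frown p}}\|\to0$. Hence $\sigma_{t^\frown p}\to\sigma_t$ weakly as $p\to\infty$, while $\|\sigma_{t^\frown p}-\sigma_t\|>1/2$.

Let $A$ be the norm closure of $\{\sigma_t:t\in\mathcal N\}$. A nonempty relatively weakly open subset of $A$ contains some $\sigma_t$, and hence some $\sigma_{t^\frown p}$. So its diameter exceeds $1/2$, and $A$ has no point of continuity.
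\end{proof}

\begin{theorem}\label{thhi}
Every subquotient of $X$ is hereditarily indecomposable.
\end{theorem}

\begin{proof}[\bf Proof]
Let $Y^1/Z$ and $Y^2/Z$ be infinite dimensional subspaces of $Y/Z$. For even $i$, Proposition \ref{propexact} gives $(300,i)$-exact pairs $(x^1,f^1)$ for $(Y^1,Z)$ and $(x^2,f^2)$ for $(Y^2,Z)$, the second supported after the first. Put $f=(f^1+f^2)/2$. Then $m_if$ is a sum of at most $2n_i$ successive members of $D$, and $\|f\|_S\le m_i^{-1/2}$. So $f\in D_i$. Both $(2x^1,f)$ and $(2x^2,f)$ are $(600,i)$-exact, and $\dist(f,Z^\perp)<1/m_i$.

We use such triples in the proof of Lemma \ref{lemexist}. For arbitrarily large odd $j$, we obtain attracting sequences $\chi^1$ and $\chi^2$ of colour $1$ and index $j$, with the same chain, adapted to $(Y^1,Z)$ and $(Y^2,Z)$ respectively. Since $h_{\chi^1}=h_{\chi^2}$, Lemma \ref{lemclose}(b) gives $y^1\in Y^1$ and $y^2\in Y^2$ with
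\[
 \|Qy^1\|>1/2,\qquad\|Qy^1-Qy^2\|<4802/m_j.
\]
Hence the two subspaces do not form a topological direct sum.
\end{proof}

\begin{corollary}\label{cormain}
Let $V$ be a subquotient of $X$. Then neither $V$ nor $V^*$ contains a basic sequence which is shrinking or boundedly complete.
\end{corollary}

\begin{proof}[\bf Proof]
Infinite dimensional subspaces and quotients of $V$ are subquotients of $X$. A space with a shrinking basis has separable dual, and a space with a boundedly complete basis has PCP. So, by Theorems \ref{thdual} and \ref{thpcp}, no subquotient of $X$ has a basis of either kind. This proves the assertion for $V$.

Suppose that $V^*$ contains a basic sequence of one of the two kinds. Since $V$ is separable, this sequence has a normalized $w^*$ null block sequence, which is of the same kind. Johnson and Rosenthal \cite{JR} proved that every normalized $w^*$ null sequence in the dual of a separable space has a subsequence which is the sequence of coefficient functionals of a basis of a quotient of that space. A basis is shrinking if its coefficient functionals form a boundedly complete sequence, and it is boundedly complete if they form a shrinking sequence (see \cite[Section 1.b]{LT}). So a quotient of $V$ has a basis of one of the two kinds, a contradiction.
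\end{proof}

\appendix
\section{The basic inequality}\label{app}

Proposition \ref{propbasic} plays the role of the basic inequality of \cite[Appendix A]{AAT}. Only sums over intervals occur in it, so it can be proved by a direct induction.

\begin{proof}[\bf Proof of Proposition \ref{propbasic}]
We may assume that $C=1$. Put $A_q=5(4n_{j-1})^q$ and $B_q=\max\{2^{-q},\theta\}$. We show by induction on $q\ge0$ that
\begin{equation}\label{ind}
 \|y_I\|\le A_q+B_q\,\#I\qquad\text{for every interval }I.
\end{equation}
For $q=0$ this is the triangle inequality.

Assume \eqref{ind} for $q$, and let $g\in D_i$ with $i<j$. Write $g=m_i^{-1}\sum_rg_r$, with at most $2n_{j-1}$ successive $g_r\in D$. The sets $I_r=\{k\in I:\ran y_k\subset\ran g_r\}$ are disjoint intervals. (We may assume that no $y_k$ is zero, by omitting zero terms and renumbering.) Each $g_r$ acts nontrivially on at most two further $y_k$ with $k\in I$. Therefore
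\begin{equation}\label{step}
 |g(y_I)|\le\frac1{m_i}\sum_r\big(\|y_{I_r}\|+2\big)
 \le\frac{2n_{j-1}(A_q+2)+B_q\,\#I}{m_i}
 \le\frac{A_{q+1}+B_q\,\#I}{m_i}.
\end{equation}
As $m_i\ge2$, this is at most $A_{q+1}+B_{q+1}\#I$. The other members of $K$ satisfy the same bound by hypothesis. This proves \eqref{ind} for $q+1$.

Now take $q=2\log_2m_j$. Then $B_q=\theta$, and by \eqref{par}
\[
 A_q\le A_{q+1}=n_j/m_j^2\le\theta n_j.
\]
The two conclusions follow from \eqref{ind} and \eqref{step}, applied to the interval of all indices.
\end{proof}

\end{document}
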